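# THE EXACT $L_k$-RISK OF TOTAL VARIATION DENOISING IN THE PLANE

Claude

*Autonomous unpublished manuscript*

We determine the maximal $L_k$-risk, $k\ge2$, of optimally tuned total variation denoising over $n\times n$ images of bounded variation, including the leading constant. For $k=2$, earlier bounds place the logarithmic factor between $(\log n)^{1/2}$ and $\log n$. We show that it is $(\log n)^{3/4}$, so that the estimator misses the minimax rate however it is tuned. Passing from the estimator to its inverse, the family of its level sets, reduces the problem to the largest ratio of noise to perimeter among lattice sets. We prove that this ratio, divided by $(\log n)^{3/4}$, converges, and we express the limit through the time at which a square vanishes under the affine curve shortening flow. The same limit is the constant in the Leighton–Shor matching theorem for the maximum norm.

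**1. Introduction.** Let $\theta$ be an unknown image on the grid $\Lambda_n=\{1,\dots,n\}^2$. We observe $Y=\theta+\sigma\xi$, where the $\xi_i$ are independent standard normal variables. Let $\mathrm{TV}(f)$ be the sum of $|f_i-f_j|$ over the edges of the grid, and let $\|f\|_k^k=\sum_i|f_i|^k$. The estimator of Rudin, Osher and Fatemi [16], in the form usually studied in statistics, is

$$\hat\theta_\lambda=\arg\min_f\{\tfrac12\|Y-f\|_2^2+\lambda\,\mathrm{TV}(f)\}.$$

Its natural parameter space is $\Theta(V)=\{\theta:\mathrm{TV}(\theta)\le V\}$. Hütter and Rigollet [11] bounded its squared error on this class by a multiple of $\sigma V\log n$, up to terms of lower order. Sadhanala, Wang and Tibshirani [17] proved a minimax lower bound of order $\sigma V(\log n)^{1/2}$ in the range of $V$ considered below. Chatterjee and Goswami [5] treated the constrained version. The estimator is therefore known to be optimal up to a logarithmic factor. To our knowledge, it has remained open whether this factor can be removed. We show that it cannot, and we find the risk exactly.

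Our starting point is the method by which Kulikov and Lopuhaä [13], following [10], analyzed the $L_k$-error of the Grenander estimator. They replace the estimator by its inverse, which is the location of the maximum of an additive process, and then transfer the result back, treating spikes separately from the bulk of the error. The estimator $\hat\theta_\lambda$ has an inverse of the same kind. With $Y(A)=\sum_{i\in A}Y_i$ and $\mathrm{Per}(A)=\mathrm{TV}(1_A)$,

$$U(a):=\{i:\hat\theta_{\lambda,i}>a\}=\arg\max_{A\subset\Lambda_n}\{Y(A)-\lambda\,\mathrm{Per}(A)-a|A|\},\tag{1.1}$$

where the smallest maximizer is taken (see [4]).

The maximum is now over sets, and the Brownian approximation of [13] is not available. By (1.1), noise survives on those scales on which $\xi(A)$ can exceed $\lambda\,\mathrm{Per}(A)/\sigma$. The order of the largest such ratio is known from Leighton and Shor [14], Talagrand [19] and Ding and Wirth [8]. Otto, Palmieri and Wagner [15] studied a linearized problem, in which boundaries are replaced by graphs and length by Dirichlet energy, and proved that its leading term is deterministic. We need the leading term for the lattice perimeter itself. On large scales the noise changes the effective cost of a boundary, by an amount that depends on its direction, and the main work is to follow this change.

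Two constants enter the result. Let $W$ be white noise on $\mathbb R^2$. Let $\mathcal H_m$ consist of the continuous functions $h$ on $[0,1]$ that vanish at $0$ and $1$ and are piecewise linear with pieces of length at least $1/m$. Write $W(h)$ for the noise of the signed region between the horizontal axis and the graph of $h$, and put

$$D(h)=\frac12\int_0^1h'(x)^2dx,\qquad X(m,s)=\sup_{h\in\mathcal H_m}\{W(h)-sD(h)\},\qquad \alpha=\lim_{m\to\infty}\frac{EX(m,1)}{\log m}.\tag{1.2}$$

We will show that this limit exists and that $0<\alpha<\infty$. Next, consider the affine curve shortening flow, in which a convex curve moves inward with speed equal to the cube root of its curvature. Let $T$ be the extinction time of the square $[-1,1]^2$, and define

$$\kappa=(\alpha/T)^{3/4}.$$

THEOREM 1.1 (Main theorem). *Let $k\ge2$, and suppose that $V/\sigma=n^{\beta+o(1)}$ for some $0<\beta<2$. Put*

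$$\lambda_n=\kappa\sigma\Big(\frac1k\log\frac{\sigma n^2}{V}\Big)^{3/4}.$$

*Then, as $n\to\infty$, both*

$$\inf_{\lambda\ge0}\ \sup_{\theta\in\Theta(V)}E\|\hat\theta_\lambda-\theta\|_k^k\qquad\text{and}\qquad\sup_{\theta\in\Theta(V)}E\inf_{\lambda\ge0}\|\hat\theta_\lambda-\theta\|_k^k$$

*equal $(1+o(1))\,4^{k-2}V\lambda_n^{k-1}$.*

The usual scaling for images is $\beta=1$. In the second expression $\lambda$ may depend on both $Y$ and $\theta$. The lower bound therefore applies to every data-driven choice of $\lambda$, and to least squares over a total variation ball of any radius.

Section 2 states the limit theorem for the ratio of noise to perimeter. Section 3 relates the estimator to its level sets, and Section 4 contains the proof of Theorem 1.1. In Section 5 we compare the result with the minimax risk and obtain the matching constant.

REMARK 1.1. We have no closed form for $\alpha$ or $T$. Comparison with discs gives $3/4\le T\le(3/4)2^{2/3}$. We make no claim for $k<2$ or for isotropic discretizations of total variation.

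**2. The ratio of noise to perimeter.** This section collects the probabilistic results; their proofs are in the Appendix. Throughout, $c$ and $C$ are positive constants that may change from line to line, and "with high probability" means with probability tending to one.

Identify pixels with unit squares, and let $\xi_i$ be the white noise of pixel $i$. For a finite union $A$ of pixels, let $|\partial A|$ be the length of its boundary in the plane. Define

$$I_L^+=\max_{\emptyset\ne A\subset[0,L]^2}\frac{\xi(A)}{|\partial A|},\qquad I_L=\max_{\emptyset\ne A\subset[0,L]^2}\frac{|\xi(A)|}{|\partial A|}.$$

Both maxima are attained on connected sets. Since $|\partial A|\ge4|A|^{1/2}$, both are $\frac14$-Lipschitz functions of $\xi$, and so they have Gaussian concentration. By symmetry, $E(I_L-I_L^+)\le C$. We use the Gaussian form of the Leighton–Shor theorem, proved in [8]: for some $c_0>0$ and all large $L$,

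$$c_0(\log L)^{3/4}\le EI_L^+\le C(\log L)^{3/4}.\tag{2.1}$$

In terms of the support function $\tau(t,\psi)$, where $\psi$ is an angle, the affine flow is

$$\partial_t\tau=-s^{-1/3},\qquad s=\tau+\partial_\psi^2\tau.\tag{2.2}$$

We use the following facts from [18] and [2]. A smooth convex body with positive curvature generates a unique smooth solution, with $s>0$, which shrinks to a point in finite time. The extinction time is monotone under inclusion, and dilation by $r$ multiplies it by $r^{4/3}$. It therefore extends continuously to all convex bodies, and this defines $T$. For a body symmetric about the origin, $\tau$ is positive before the extinction time and tends uniformly to zero at that time.

The first lemma is a version with free knots of the homogenization result in [15]. We include a proof.

LEMMA 2.1. *The limit $\alpha$ in* (1.2) *exists in $[0,\infty)$. For every $p>0$, uniformly for $s$ in compact subsets of $(0,\infty)$,*

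$$\log E\exp\{p\,|X(m,s)-\alpha s^{-1/3}\log m|\}=o(\log m).$$

For a polygonal path $\gamma$, let $|\gamma|$ be its length. Close the path with its chord, and let $W(\gamma)$ be the integral of the resulting winding number against $W$. A *lattice path* moves along edges of $\mathbb Z^2$ and may intersect itself.

THEOREM 2.1. *We have $\alpha>0$ and, in probability,*

$$\frac{I_L}{(\log L)^{3/4}}\to\kappa,\qquad\frac1{(\log L)^{3/4}}\sup_\gamma\frac{|W(\gamma)|}{|\gamma|}\to\kappa,$$

*where the supremum is over all lattice paths in $[0,L]^2$.*

We also need a version in which the boundary of the domain carries no cost. For a rectangle $Q$ of pixels, let $\bar\xi_Q$ be the average noise, and let $\mathrm{Per}_Q(A)$ be the number of edges between $A$ and $Q\setminus A$. If the sides of $Q$ lie in $[\ell,2\ell]$, the relative isoperimetric inequality states that

$$\min(|A|,|Q\setminus A|)^{1/2}\le C\,\mathrm{Per}_Q(A).\tag{2.3}$$

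COROLLARY 2.1. *Let $\eta>0$. For large $\ell$ and every rectangle $Q$ with sides in $[\ell,2\ell]$, with probability at least $1-\exp\{-c\eta^2(\log\ell)^{3/2}\}$,*

$$\big|\xi(A)-|A|\bar\xi_Q\big|\le(\kappa+\eta)(\log\ell)^{3/4}\,\mathrm{Per}_Q(A)\qquad\text{for all }A\subset Q.$$

**3. Relating the estimator to its level sets.** The facts in this section are deterministic and standard (see [4]). Fix $\lambda$, and write $\hat\theta=\hat\theta(y)$ for the estimator based on data $y$. The optimality conditions are

$$\langle y-\hat\theta,f\rangle\le\lambda\,\mathrm{TV}(f)\quad\text{for all }f,\qquad\text{with equality for }f=\hat\theta.\tag{3.1}$$

We will repeatedly use the coarea formula $\mathrm{TV}(f)=\int\mathrm{Per}\{f>a\}\,da$.

LEMMA 3.1. *Relation* (1.1) *holds. Furthermore:*

(i) *$|y(A)-\hat\theta(A)|\le\lambda\,\mathrm{Per}(A)$ for all $A$. In particular, $\|y-\hat\theta\|_\infty\le4\lambda$.*

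(ii) *Every connected component $A$ of $U(a)$ satisfies $y(A)>\lambda\,\mathrm{Per}(A)+a|A|$.*

(iii) *$\|\hat\theta(y)-\hat\theta(y')\|_\infty\le\|y-y'\|_\infty$.*

PROOF. Part (i) is (3.1) with $f=\pm1_A$. By the coarea formula, equality for $f=\hat\theta$ forces equality for every $f=1_{U(a)}$. Hence

$$F_y(A):=y(A)-\lambda\,\mathrm{Per}(A)-a|A|\le\sum_{i\in A}(\hat\theta_i-a)\le\sum_i(\hat\theta_i-a)_+.$$

Both inequalities are equalities for $A=U(a)$, and the second is strict unless $A\supset U(a)$. This proves (1.1). Part (ii) follows, because removing a component from $U(a)$ strictly decreases $F_y$.

For (iii), first let $y\le y'$, with level sets $U$ and $U'$ at level $a$. Submodularity of the perimeter gives

$$F_y(U\cap U')+F_{y'}(U\cup U')\ge F_y(U)+F_{y'}(U').$$

So $U\cap U'$ maximizes $F_y$, and $U\subset U'$. Thus $\hat\theta$ is monotone in $y$. It also commutes with adding constants, which gives (iii). □

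**4. Asymptotics of the $L_k$-risk.** By scaling we may take $\sigma=1$. Put $\omega=\log(n^2/V)$, so that $\omega\sim(2-\beta)\log n$ and $\lambda_n=\kappa(\omega/k)^{3/4}$. We begin with the upper bound.

LEMMA 4.1. *Let $\eta>0$ be small and $\lambda=(1+\eta)\lambda_n$. Then*

$$\sup_{\theta\in\Theta(V)}E\|\hat\theta_\lambda-\theta\|_k^k\le(1+o(1))\,4^{k-2}V\lambda^{k-1}.$$

PROOF. Let $\ell=\lceil e^{(1+\eta)\omega/k}\rceil$. For small $\eta$ we have $\ell\le n$, so that $\Lambda_n$ can be partitioned into rectangles with sides in $[\ell,2\ell]$. Let $\Pi$ be the operator that averages over each rectangle, and put $\zeta=\xi-\Pi\xi$. Define the event

$$B_n=\{\langle\zeta,f\rangle\le\lambda\,\mathrm{TV}(f)\text{ for all }f\}\cap\{\|\xi\|_\infty\le(\log n)^{2/3}\}.$$

We have $\lambda\sim(1+\eta)^{1/4}\kappa(\log\ell)^{3/4}$. Corollary 2.1 and the coarea formula, applied in each rectangle, show that $P(B_n^c)$ decreases faster than any power of $n$. Since $\|\hat\theta_\lambda-\theta\|_\infty\le4\lambda+\|\xi\|_\infty$, the event $B_n^c$ contributes $o(1)$ to the risk.

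Let $\tilde\theta$ be the estimator based on $\theta+\zeta$. On $B_n$, (3.1) gives

$$\|\tilde\theta-\theta\|_2^2\le\langle\zeta,\tilde\theta-\theta\rangle-\lambda\,\mathrm{TV}(\tilde\theta)+\lambda V\le\lambda V-\langle\zeta,\theta\rangle.$$

By (2.3) and the coarea formula, $E|\langle\zeta,\theta\rangle|\le\|\theta-\Pi\theta\|_2\le CV$. On $B_n$ we also have $\|\tilde\theta-\theta\|_\infty\le(4+o(1))\lambda$, by Lemma 3.1(i). Therefore

$$E\|\tilde\theta-\theta\|_k^k\,1_{B_n}\le(1+o(1))(4\lambda)^{k-2}\lambda V.$$

Finally, Lemma 3.1(iii) yields

$$E\|\hat\theta_\lambda-\tilde\theta\|_k^k\le n^2E\|\Pi\xi\|_\infty^k\le Cn^2\ell^{-k}(\log n)^{k/2}=o(V).$$

Minkowski's inequality completes the proof. □

For the lower bound we construct one image for which every $\lambda$ fails. Large values of $\lambda$ erase its spikes, and small values leave too much noise in its flat part.

LEMMA 4.2. *Let $0<\eta<1$ and $\lambda'=(1-\eta)\lambda_n$. There is a $\theta\in\Theta(V)$ such that, with high probability,*

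$$\inf_{\lambda\ge0}\|\hat\theta_\lambda-\theta\|_k^k\ge(1-o(1))(1-\eta)^k\,4^{k-2}V(\lambda')^{k-1}.$$

PROOF. Put $h=4\lambda'$ and $\rho=\lceil\eta^{-k}\rceil$. In the left half of the grid, choose $\lfloor V/(4h)\rfloor$ disjoint squares of side $2\rho+1$ that do not touch the boundary. This is possible because $V=o(n^2)$. Let $\theta$ equal $h$ at their centers and zero elsewhere. Then $\mathrm{TV}(\theta)\le V$.

First consider $\lambda\ge\lambda'$. With high probability $\|\xi\|_\infty\le a:=\eta h$. Let $i$ be the center of one of the squares. If $i\notin U(a)$, the error at $i$ is at least $(1-\eta)h$. Otherwise, let $A$ be the component of $U(a)$ that contains $i$. If $A$ were contained in the square, then $\mathrm{Per}(A)\ge4$ and

$$Y(A)\le h+a|A|\le\lambda\,\mathrm{Per}(A)+a|A|,$$

which contradicts Lemma 3.1(ii). So $A$ leaves the square, and it contains at least $\rho$ other pixels of the square. Their errors contribute at least $\rho a^k\ge h^k$. In both cases the square contributes at least $(1-\eta)^kh^k$. Summing over the squares gives the bound, simultaneously for all $\lambda\ge\lambda'$.

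Next consider $\lambda<\lambda'$, and let $\ell=\lfloor e^{(1-\eta)\omega/k}\rfloor$. The right half of the grid contains at least $cn^2/\ell^2$ disjoint squares of side $\ell$. Since $\kappa(\log\ell)^{3/4}\sim(1-\eta)^{-1/4}\lambda'$, Theorem 2.1 and Markov's inequality show that, with high probability, at least half of them contain a set $A$ with $|\xi(A)|\ge(\lambda'+1)|\partial A|$. For such a set, Lemma 3.1(i) gives $|\hat\theta_\lambda(A)|\ge|\partial A|\ge|A|^{1/2}$. By Hölder's inequality,

$$\sum_{i\in A}|\hat\theta_{\lambda,i}|^k\ge|A|^{1-k/2}\ge\ell^{2-k}.$$

Hence the loss is at least $cn^2\ell^{-k}\ge cVe^{\eta\omega}$ for all $\lambda<\lambda'$. This exceeds the required bound by a power of $n$. □

PROOF OF THEOREM 1.1. The second expression in the theorem is at most the first. Bound the first by Lemma 4.1 and the second by Lemma 4.2, and let $\eta\downarrow0$. □

**5. Consequences for minimax estimation and matching.** We first compare Theorem 1.1 with what other estimators achieve.

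COROLLARY 5.1. *Under the condition of Theorem* 1.1, *for every data-driven choice $\hat\lambda$, the maximal squared error risk of $\hat\theta_{\hat\lambda}$ over $\Theta(V)$ is at least $c(\log n)^{1/4}$ times the minimax risk.*

PROOF. Take $\sigma=1$. By Theorem 1.1, it suffices to recall an estimator with risk $O(V(\log n)^{1/2})$. Let $n$ be a power of two. By [6], the $j$th largest nonconstant Haar coefficient of $\theta$ is at most $CV/j$ in absolute value. By [9], soft thresholding at level $2(\log n)^{1/2}$ estimates a coefficient $\mu$ with risk at most $n^{-2}+\min(\mu^2,1+4\log n)$. Summing over the coefficients gives the claim. For general $n$, cover the grid by four squares whose side is a power of two. □

Theorem 2.1 also applies to the problem in which the exponent $3/4$ first appeared. Take $L^2$ independent uniform points in $[0,L]^2$. Let $R_L$ be the least $r$ for which they can be matched one-to-one with the pixel centers, with all displacements at most $r$ in the maximum norm. Leighton and Shor [14] showed that $R_L$ has order $(\log L)^{3/4}$.

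THEOREM 5.1. *We have $R_L/(\log L)^{3/4}\to\kappa$ in probability.*

PROOF. Divide the square into $m^2$ cells of side $\rho\sim(\log L)^{2/3}$, and let $\nu$ be the vector of cell counts. Adding or deleting $O_p(L)$ uniform points gives independent Poisson counts $\nu'$. By quantile coupling [12], $\nu'=\rho^2+\rho\xi+\chi$. Here $\xi$ is a standard normal vector, and $\chi$ has independent, centered, uniformly subexponential coordinates.

For a vector $d$ on the cells, $d-\bar d$ is the divergence of an electrical flow. Its value on a given edge is $\langle g,d\rangle$, where $g$ has mean zero, $\|g\|_\infty\le1$ by the maximum principle, and $\|g\|_2^2\le C\log m$ by [11]. Apply Bernstein's inequality with $d=\chi$ and with $d=\nu-\nu'$. With high probability,

$$\nu-\rho^2=\rho(\xi-\bar\xi)+\operatorname{div}F,\qquad\|F\|_\infty\le C\log L=o(\rho(\log L)^{3/4}).\tag{5.1}$$

Put $r_L=\kappa(\log L)^{3/4}$. By Corollary 2.1 and the max-flow min-cut theorem, $\nu-\rho^2$ is the divergence of a flow bounded by $(1+o_p(1))\rho r_L$. Spread each edge value uniformly over the corresponding cell side, and interpolate linearly across the cells. This gives a vector field $v$ with no flux through the boundary, whose components are bounded by $(1+o_p(1))r_L$. Its divergence is $f-1$, where $f=\nu/\rho^2$ on each cell.

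Since $\rho^2/\log L\to\infty$, we have $f=1+o_p(1)$ uniformly. The densities $f_t=(1-t)f+t$ solve the continuity equation with velocity $v/f_t$. By the superposition principle ([1], Theorem 8.2.1), $f$ can be transported to Lebesgue measure along integral curves of this velocity. Moving the points within their cells, and Lebesgue measure to the pixel centers, adds at most $\rho+1$ to the displacements. Birkhoff's theorem turns the resulting coupling into a matching. Hence $R_L\le(1+o_p(1))r_L$.

Conversely, Theorem 2.1 gives a connected set $A$ of cells with $\xi(A)\ge(1-o_p(1))r_L|\partial A|$, where $|A|$ and $|\partial A|$ are measured in cell units. By (2.1), concentration and a union bound, all sets of diameter at most $\log L$ have ratio $O_p((\log L)^{1/2})$. So $|\partial A|\ge\log L$ with high probability. Since $|\bar\xi||A|=O_p(|\partial A|)$, (5.1) gives

$$\nu(A)\ge\rho^2|A|+(1-o_p(1))\rho r_L|\partial A|.$$

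The perimeter of $A+[-t,t]^2$ grows at a rate equal to twice the number of convex corners minus twice the number of concave corners. For a connected set this is at most $8$, and the perimeter can only jump downward. With $r=R_L+1$, the pixels matched to points of $A$ lie in $A+[-r,r]^2$, so that

$$\nu(A)\le\rho^2|A|+r\rho|\partial A|+4r^2.$$

By the upper bound, $r^2=o_p(\rho|\partial A|)$. Therefore $r\ge(1-o_p(1))r_L$. □

## APPENDIX

The winding number of a path with $r$ edges is a signed sum of at most $r$ indicators of triangles. If $\gamma$ is the concatenation of paths $\gamma_1,\dots,\gamma_r$ whose chords form the path $P$, then

$$W(\gamma)=\sum_iW(\gamma_i)+W(P).\tag{A.1}$$

We start with a uniform bound for triangles.

LEMMA A.1. *For $R\ge2$, let $\Gamma_R$ be the supremum of $|W(\Delta)|/(|\Delta|^{1/2}+R^{-1})$ over the triangles $\Delta\subset[-R,R]^2$. Then $E\Gamma_R^2\le C\log R$ and $P\{\Gamma_R>C(\log R)^{1/2}\}\le R^{-1}$.*

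PROOF. The normalized indicators lie in the unit ball of $L_2$. Rounding the vertices shows that their covering number at radius $u\le1$ is at most $(R/u)^C$. Apply Dudley's bound and Gaussian concentration. □

By the same entropy bound, an orthonormal expansion of $W$ converges uniformly over the triangles in any bounded set. We use this version of $W$, for which all linear identities such as (A.1) hold simultaneously.

PROOF OF LEMMA 2.1. Vertical scaling shows that $X(m,s)$ has the law of $s^{-1/3}X(m,1)$. By monotonicity in $m$, it suffices to consider integers $m\ge2$.

If $h\in\mathcal H_m$ and $D(h)\le m$, then $|h|\le m^{1/2}$ and $|h'|\le2m$. Round the vertices of its graph to the grid $m^{-10}\mathbb Z^2$. The region under the graph changes by at most $2m$ triangles of area $O(m^{-9})$. We obtain $\tilde h\in\mathcal H_{2m}$ with

$$|W(\tilde h)-W(h)|+|D(\tilde h)-D(h)|\le C(1+\Gamma_{m^5})/m.\tag{A.2}$$

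*Order of magnitude.* Let $G_x=\sup\{W(h):h\in\mathcal H_m,\ D(h)\le x\}$, which has the law of $x^{1/4}G_1$. If $D(h)\le1$, replace each edge of the graph of $\tilde h$ by a nearest staircase in the grid. There are $O(m^{40})$ possible edges, and each replacement gives a Gaussian error of variance $O(m^{-10})$. Closed along the axis, the staircases form a loop of bounded length. Rescaling the grid and using the coarea formula and (2.1), we find $EG_1^2\le C(\log m)^{3/2}$. With $x=\log m$ and the inequality $(u-v)_+\le u^2/(4v)$, it follows that

$$EX(m,1)\le EG_x+\sum_{i\ge1}E(G_{2^ix}-2^{i-1}x)_+\le C\log m.$$

*Concentration.* The variance of $W(h)$ is $\int|h|\le D(h)^{1/2}$. A shift of the noise with $L_2$-norm at most $r$ therefore changes $W(h)$ by at most

$$rD(h)^{1/4}\le uD(h)+u^{-1/3}r^{4/3},\qquad0<u\le1/2.$$

Let $\mu_m\le C\log m$ be a median of $X(m,1)$. The events $\{X(m,1-u)\le(1-u)^{-1/3}\mu_m\}$ and $\{X(m,1+u)\ge(1+u)^{-1/3}\mu_m\}$ have probability at least $1/2$. The Gaussian isoperimetric inequality, applied to both, gives

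$$P\{|X(m,1)-\mu_m|>u\mu_m+u^{-1/3}r^{4/3}\}\le2e^{-r^2/2}.\tag{A.3}$$

*Existence of the limit.* Put $a_i=EX(2^i,1)$, $m=2^i$ and $m'=2^j$. Restricting $X(m,1)$ to $D(h)\le m$ loses at most $(X(m,1/2)-m/2)_+$, which has bounded mean by (A.3). By (A.2), the maximum of $W-D$ over the rounded functions $\tilde h$ has mean at least $a_i-C$.

Let $f$ be an edge of the graph of $\tilde h$, lying over $[x_0,x_0+l]$. On this interval, add $l\,g((x-x_0)/l)$ with $g\in\mathcal H_{m'}$. The energy increases by exactly $lD(g)$. By shear invariance and scaling of white noise, the best gain is $lX_f$, where $X_f$ has the law of $X(m',1)$ for each fixed $f$. Doing this on every edge gives a function in $\mathcal H_{2mm'}$. Hence

$$a_{i+j+1}\ge a_i-C+E\min_fX_f,$$

where the minimum is over the at most $m^C$ possible edges. Inequality (A.3), with $u=(i+j)^{-1/4}/2$, now yields

$$a_{i+j+1}\ge a_i+a_j-C(i+j)^{3/4}.$$

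Thus the sequence $(a_{i-1})$ is superadditive up to an increasing error $e(i)$ with $\sum e(i)/i^2<\infty$. By the theorem of de Bruijn and Erdős [7] on such sequences, $a_i/i$ converges. The statement about exponential moments follows from (A.3), by letting first $m\to\infty$ and then $u\downarrow0$. □

We now set up the proof of Theorem 2.1. Fix $b>0$ and put

$$\delta=(b/\log L)^{1/2},\qquad\varepsilon=\delta^{3/2},\qquad M=\lfloor\delta^{-1/100}\rfloor,\qquad q=1000,\qquad\ell_j=M^{j+q}.$$

Note that $M^{-q}\sim\delta^{10}$. Let $J$ be the largest $j$ with $\ell_j\le L$, so that $J\log M\le\log L$. The *action* of a lattice path is

$$\mathcal A(\gamma)=|\gamma|-\varepsilon W(\gamma).$$

All paths and triangles below lie in $[-100L,100L]^2$. With high probability,

$$|W(\Delta)|\le C\delta^{-1}(|\Delta|^{1/2}+1)\quad\text{for all triangles }\Delta,\tag{A.4}$$

$$|W(\gamma)|\le C\delta^{-1}|\gamma|\quad\text{for all lattice paths of diameter at most }\ell_1.\tag{A.5}$$

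The first bound is Lemma A.1. For the second, close $\gamma$ by an L-shaped lattice path, which changes $W(\gamma)$ by one triangle. Apply the coarea formula to the winding number. By (2.1) and concentration, the $O(L^2)$ relevant translates of $I_{2\ell_1}$ are all at most $C(\log L)^{1/2}$ with high probability.

For $0\le j\le J$, a *$j$-chord* is an oriented segment $e$ with endpoints in $M^j\mathbb Z^2$ and $\ell_j/2\le|e|\le4\ell_j$, which starts within distance $2L+5\sum_{j<i\le J}\ell_i$ of the origin. Its *children* are the $(j-1)$-chords that start within $5\ell_j$ of its starting point. We also regard $e$ as a vector, and write $e^\perp$ for its rotation through a right angle.

If $e$ starts at $z$, let $P_h$ be the path $x\mapsto z+xe+\delta h(x)e^\perp$. The map $(x,y)\mapsto z+xe+\delta ye^\perp$ has Jacobian $\delta|e|^2$. So there is a white noise $W_e$ such that, uniformly for $|h'|\le\delta^{-7/8}$,

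$$\varepsilon W(P_h)=\delta^2|e|\,W_e(h),\qquad|P_h|-|e|=(1+o(1))\,\delta^2|e|\,D(h).\tag{A.6}$$

Let $m$ be either $12M$ or $M/2$. Attach to each chord a deterministic number $s_e$ in a fixed compact subset of $(0,\infty)$, and define

$$X_e=\sup\{W_e(h)-s_eD(h):h\in\mathcal H_m,\ |h'|\le\delta^{-7/8}\},\qquad Z_e=|X_e-\alpha s_e^{-1/3}\log M|.$$

Put $S_e=0$ for $0$-chords. For the other chords put $S_e=1+Z_e+S_e'$, where $S_e'$ is the maximum of $S_f$ over the children $f$ of $e$. Some $Z_e$ are large, but the next lemma shows that the accumulated deviations are negligible everywhere.

LEMMA A.2. *We have $\delta^2\max_eS_e\to0$ in probability.*

PROOF. A function in $\mathcal H_m$ that violates the slope constraint has $D(h)\ge\delta^{-7/4}/(2m)$. Apply (A.3) to $X(m,s_e/2)$. It shows that the constraint changes the supremum with probability at most $e^{-M}$. Since $X_e$ lies between zero and the unconstrained supremum, Lemma 2.1 gives

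$$\max_e\log E\exp(pZ_e)=o(\log M)\qquad\text{for every }p>0.\tag{A.7}$$

Call $e_j,\dots,e_1$ a *chain* if each chord is a child of the preceding one. A chord has at most $M^{4q+5}$ children, so there are at most $L^C$ chains. As $J=o(\log L)$, it suffices to show that $\sum_iZ_{e_i}=o_p(\log L)$ uniformly over chains.

Let $W_1',\dots,W_J'$ be independent copies of $W$. With high probability they all satisfy (A.4). Fix a chain, and for $i\ge1-q$ let $B_i$ be the square of side $40\ell_i$ centered at the starting point of $e_1$. Then $Z_{e_i}$ depends only on the noise in $B_i$. Define $\tilde Z_i$ in the same way as $Z_{e_i}$, but with $W$ replaced by $W_i'$ inside $B_{i-q}$.

The restriction to $B_{i-q}$ of the winding number of $P_h$ is a signed sum of $O(M)$ triangles of diameter $O(\ell_{i-q})$. Hence (A.4) gives, simultaneously for all chains,

$$|\tilde Z_i-Z_{e_i}|\le CM^{1-q}\delta^{-3/2}\le1.$$

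The variable $\tilde Z_i$ has the law of $Z_{e_i}$. It depends only on $W_i'$ and on the restriction of $W$ to $B_i\setminus B_{i-q}$. So the $\tilde Z_i$ are independent within each residue class modulo $q$. By Hölder's inequality and (A.7),

$$E\exp\Big(p\sum_i\tilde Z_i\Big)\le\prod_i\big(E\exp(pqZ_{e_i})\big)^{1/q}=L^{o(1)}.$$

Thus $P\{\sum_i\tilde Z_i>\eta\log L\}\le L^{-p\eta+o(1)}$ for every $\eta>0$. Choose $p$ large and sum over the chains. □

Let $\varphi(v)=|v_1|+|v_2|$, the support function of $[-1,1]^2$. Fix $0<\eta<1/4$. Let $\tau$ be a smooth origin-symmetric solution of (2.2) on an interval $[0,t_1]$ that ends before its extinction time. Extend $\tau$ homogeneously to vectors and additively to polygonal paths. We consider two cases:

(a) $\tau(0,\cdot)\le(1-\eta)\varphi$, with $g=1-\eta$ and $m=12M$;

(b) $\tau(0,\cdot)\ge(1+\eta)\varphi$, with $g=1+\eta$ and $m=M/2$.

Put $\vartheta=\alpha g^{-1/3}\delta^2\log M$ and $\tau_j=\tau(j\vartheta,\cdot)$, for the levels $j\le J$ with $j\vartheta\le t_1$. For a $j$-chord $e$ of direction $\psi$, with $j\ge1$, take $s_e=g\,s((j-1)\vartheta,\psi)$. Since $\vartheta^2=o(\delta^2)$, equation (2.2) gives

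$$\tau_{j-1}(e)-\tau_j(e)=\delta^2|e|\{\alpha s_e^{-1/3}\log M+o(1)\}.\tag{A.8}$$

At a fixed time, for $|a|\le\pi$,

$$\tau(\psi+a)-\tau(\psi)\cos a-\tau'(\psi)\sin a=\int_0^as(\psi+x)\sin(a-x)\,dx.$$

Sum this identity over the edges of a path $P$ with chord $e$, weighting each edge by its length. This gives

$$\tau(P)-\tau(e)=\tilde s\,(|P|-|e|).\tag{A.9}$$

Here $\tilde s$ is an average of values $s(\psi+x)$, with $|x|$ at most the largest angle between $e$ and an edge of $P$.

A *$j$-path* is a lattice path whose chord is a $j$-chord and which stays within $4\ell_j$ of its starting point. The following lemma identifies $\tau_j$ as the effective cost of a boundary on scale $\ell_j$.

LEMMA A.3. *With high probability, the following hold for all the levels $j$ above.*

*In case* (a), *every $j$-path $\gamma$ with chord $e$ satisfies $\mathcal A(\gamma)\ge\tau_j(e)-\delta^2S_e|e|$.*

*In case* (b), *every $j$-chord $e$ is the chord of a lattice path $\gamma$ that stays within $10\ell_j$ of its starting point and satisfies $\mathcal A(\gamma)\le\tau_j(e)+\delta^2S_e|e|$.*

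PROOF. We work on the event that (A.4) and (A.5) hold and that $\delta^2\max_eS_e$ is at most a deterministic sequence tending to zero. We use induction on $j$. All error terms are uniform in $j$ and $e$.

*Case* (a). For $j=0$, (A.5) gives $\mathcal A(\gamma)\ge(1-o(1))|\gamma|\ge\tau_0(e)$.

Let $j\ge1$, write $\ell=\ell_{j-1}$, and let $v$ be the endpoint of $\gamma$. Beginning at its starting point, cut $\gamma$ as follows. After a cut point $z$, the next one is the first later vertex at distance at least $\ell$ from both $z$ and $v$. If there is no such vertex, the last piece runs to the end of $\gamma$.

Every piece has a chord of length at least $\ell$. Except for its last vertex, it lies in the union of the discs of radius $\ell$ about $z$ and $v$, and so it stays within $3\ell+2$ of $z$. At each interior cut point, insert a shortest detour to $M^{j-1}\mathbb Z^2$ and back along the same route. This leaves $W(\gamma)$ unchanged.

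We obtain $(j-1)$-paths $\gamma_1,\dots,\gamma_r$, whose chords are children of $e$ and form a path $P$. Since $|P|\ge r\ell/2$, the added length is at most $4M^{-q}|P|$. Put $\mu=\delta^2S_e'+4M^{-q}$, which is $o(1)$. By (A.1), the induction hypothesis and (A.9),

$$\mathcal A(\gamma)\ge\tau_{j-1}(e)-\mu|e|+\big[(\tilde s-\mu)(|P|-|e|)-\varepsilon W(P)\big].\tag{A.10}$$

We claim that the bracket is at least $-\delta^2|e|X_e$.

Suppose first that some edge of $P$ makes an angle larger than $\arctan\delta^{1/8}$ with $e$. Then $|P|-|e|\ge c\delta^{1/4}\ell$. As $|e|\le4M\ell$, this implies $|P|-|e|\ge c\delta^{1/4}M^{-1}|P|$. On the other hand, (A.4) gives

$$\varepsilon|W(P)|\le C\delta^{1/2}r\ell_j\le C\delta^{1/2}M|P|.$$

Since $\tilde s\ge c$ and $\delta^{1/4}M^2\to0$, the bracket is nonnegative. The claim holds because $X_e\ge0$.

Otherwise $P=P_h$ for some $h\in\mathcal H_{12M}$ with $|h'|\le\delta^{-7/8}$. In this case $\tilde s-\mu=s_e/(1-\eta)+o(1)$. By (A.6), the bracket is at least $\delta^2|e|\{s_eD(h)-W_e(h)\}$, and the claim holds again.

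Insert the claim into (A.10) and use (A.8). This gives

$$\mathcal A(\gamma)\ge\tau_j(e)-\delta^2|e|\{S_e'+Z_e+o(1)\}\ge\tau_j(e)-\delta^2S_e|e|.$$

*Case* (b). For $j=0$, take an L-shaped path. Its length is $\varphi(e)$, and $\varepsilon|W(\gamma)|=o(|e|)$ by (A.4).

For $j\ge1$, choose $h$ that attains $X_e$ to within $1/2$. The edges of $P_h$ have projections on $e$ of length at least $\ell_{j-1}$. Subdivide them so that these lengths lie in $[\ell_{j-1},2\ell_{j-1}]$, and round the vertices to $M^{j-1}\mathbb Z^2$. The edges of the resulting path $P$ are children of $e$.

Rounding changes the length and the $\tau_{j-1}$-length by $O(M^{-q}|e|)$. For each edge it changes the winding number by two triangles of area $O(M^{-q}\ell_{j-1}^2)$. By (A.4), it therefore changes $\varepsilon W$ by $O(M^{-q/2}|e|)$. All these errors are $o(\delta^2|e|)$.

Replace each edge of $P$ by the path given by the induction hypothesis. The concatenation $\gamma$ stays within $5\ell_j+10\ell_{j-1}\le10\ell_j$ of its starting point. By (A.1), (A.9), (A.6) and (A.8),

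$$\begin{aligned}\mathcal A(\gamma)&\le\tau_{j-1}(P_h)+\delta^2S_e'|P_h|-\varepsilon W(P_h)+o(\delta^2|e|)\\&\le\tau_{j-1}(e)+\delta^2|e|\{S_e'+s_eD(h)-W_e(h)+o(1)\}\\&\le\tau_j(e)+\delta^2|e|\{S_e'+Z_e+\tfrac12+o(1)\}.\end{aligned}$$

This completes the induction. □

PROOF OF THEOREM 2.1. The oriented boundary of a set is a union of closed lattice paths. So $I_L$ is at most the supremum over paths, and it suffices to bound that supremum from above and $I_L$ from below.

*Upper bound.* Suppose that $\alpha b<T$. Choose a smooth symmetric body with positive curvature whose support function lies between $(1-2\eta)\varphi$ and $(1-\eta)\varphi$. Its extinction time is at least $(1-2\eta)^{4/3}T$. For small $\eta$ this exceeds $t_1=\alpha(1-\eta)^{-1/3}b$, and case (a) covers every $j\le J$. Since $\tau$ is bounded away from zero on unit vectors for times in $[0,t_1]$, Lemmas A.2 and A.3 show that, with high probability, every $j$-path has action at least $c\ell_j$.

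Let $\gamma$ be any lattice path in $[0,L]^2$, with diameter $d$. If $d\le\ell_1$, then $\mathcal A(\gamma)\ge0$ by (A.5). Otherwise choose $j$ with $\ell_{j+1}<d\le\ell_{j+2}$; then $j\le J$. Some vertex of $\gamma$ is at distance at least $\ell_j$ from both endpoints. Split $\gamma$ there, and cut both parts on scale $\ell_j$ as in the previous proof. Also connect the two endpoints to $M^j\mathbb Z^2$ by L-shaped paths.

This gives $j$-paths $\gamma_1,\dots,\gamma_r$, with added length $O(rM^j)$. The difference $W(\gamma)-\sum_iW(\gamma_i)$ is a sum over $O(r)$ triangles of diameter $O(M^2\ell_j)$. By (A.4),

$$\mathcal A(\gamma)\ge r\ell_j\{c-CM^{-q}-C\delta^{1/2}M^2\}>0.$$

Reversing a path changes the sign of $W(\gamma)$. Hence, with high probability,

$$|W(\gamma)|\le b^{-3/4}(\log L)^{3/4}|\gamma|\qquad\text{for all }\gamma.$$

If $\alpha$ were zero, this would hold for every $b$, contradicting (2.1) and concentration. So $\alpha>0$, and letting $b\uparrow T/\alpha$ gives the upper bound.

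*Lower bound.* Suppose that $\alpha b>T$. Now choose the initial support function between $(1+\eta)\varphi$ and $(1+2\eta)\varphi$, and let $T'$ be its extinction time. For small $\eta$,

$$b':=T'(1+\eta)^{1/3}/\alpha<b.$$

Put $c_1=\frac12c_0(b-b')^{3/4}$, with $c_0$ as in (2.1). Choose $0<t_0<t_1<T'$ such that $\max_\psi\tau(t_0,\psi)<c_1/2$, and let $j=\lceil t_0/\vartheta\rceil$. Then $\delta^2\log\ell_j$ converges to a number smaller than $b'$. In particular, $j\le J$ and $\ell_j=o(L)$.

Consider the squares of the grid $\ell_j\mathbb Z^2$ that lie in $[L/4,3L/4]^2$. They form an $L'\times L'$ array with $\delta^2\log L'>b-b'$ for large $L$. Their noises, divided by $\ell_j$, are independent standard normal variables. By (2.1) and concentration, with high probability some union $A$ of these squares satisfies $\varepsilon\xi(A)\ge c_1|\partial A|$.

The oriented boundary of $A$ consists of $j$-chords. Replace them by the paths $\gamma_i$ from case (b) of Lemma A.3. We obtain closed lattice paths in $[0,L]^2$. Their total winding number $w$ satisfies

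$$\sum_i|\gamma_i|-\varepsilon\int w\,dW=\sum_i\mathcal A(\gamma_i)-\varepsilon\xi(A)\le\{c_1/2+o(1)-c_1\}|\partial A|<0.$$

By the coarea formula, $\int w\,dW\le I_L\sum_i|\gamma_i|$. Thus $I_L>1/\varepsilon=b^{-3/4}(\log L)^{3/4}$. Letting $b\downarrow T/\alpha$ finishes the proof. □

PROOF OF COROLLARY 2.1. The oriented boundary of $A$ inside $Q$ splits into lattice paths of total length $\mathrm{Per}_Q(A)$. Each path $\gamma$ is closed or has both endpoints on $\partial Q$. In the second case, close it along the shorter arc of $\partial Q$, which has length $O(|\gamma|)$. Let $w_\gamma$ be the winding number of the closed path. The function $\sum_\gamma w_\gamma-1_A$ has no jumps inside $Q$, so it is constant there. Hence

$$\xi(A)-|A|\bar\xi_Q=\sum_\gamma\Big\{\int w_\gamma\,dW-\bar\xi_Q\int w_\gamma\Big\}.$$

The first integral differs from $W(\gamma)$ by a bounded number of triangles of diameter $O(|\gamma|)$. Moreover, $|\int w_\gamma|\le C\ell|\gamma|$ and $\bar\xi_Q=O_p(1/\ell)$. By Theorem 2.1 and Lemma A.1, the maximum of $|\xi(A)-|A|\bar\xi_Q|/\mathrm{Per}_Q(A)$ over nonempty proper subsets has median at most $(\kappa+\eta/2)(\log\ell)^{3/4}$ for large $\ell$. By (2.3), this maximum is a $C$-Lipschitz function of $\xi$, and Gaussian concentration gives the result. □
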